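# Lorentzian manifolds with non-compact isotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify locally, in every dimension, the Lorentzian metrics whose local isotropy is non-compact. On a dense open set, and everywhere in the locally homogeneous case, they belong to four explicit families. We use the classification and its underlying structure theorem to prove two conjectures. The first, due to Greenwood and Leistner, concerns homogeneous spaces with indecomposable isotropy. The second, due to Mehidi and Zeghib, says that a parallel null vector field on a compact Lorentzian manifold has equicontinuous flow. We also prove the conjecture of Globke and Leistner on locally homogeneous pp-waves.

## 1. Introduction

Throughout, $(M,g)$ is a smooth connected Lorentzian manifold of dimension $n+2\ge3$. Its *isotropy algebra* $\mathfrak h_p\subset\mathfrak{so}(T_pM)$ consists of the germs of Killing fields vanishing at $p$. We call $\mathfrak h_p$ *non-compact* if it fixes no timelike vector. A linear group or algebra is *indecomposable* if it preserves no proper non-zero non-degenerate subspace.

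A locally homogeneous metric with compact isotropy becomes a locally homogeneous Riemannian metric after a change of sign along an invariant timelike direction. The specifically Lorentzian symmetries are therefore those with non-compact isotropy. Plane waves are the basic examples, and both [GlL] and [GrL] ask how far symmetry forces a metric to be a plane wave.

**Previous results.**

* Metrics with isotropy were classified in dimension four by Cahen and Defrise [CD]; see also MacCallum [Ma]. For dimension three see [DZ, Fr].
* In higher dimensions, completely reducible isotropy is essentially understood [Ze, MCWH, ACG]. In particular, irreducible isotropy forces constant curvature.
* In the remaining case the isotropy contains null rotations. Here Zeghib's work [Ze] gives a totally geodesic null foliation. Greenwood and Leistner [GrL] obtain a plane wave in dimension at least four if there is an Ambrose–Singer connection with indecomposable, non-irreducible holonomy.

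We settle this remaining case without assuming homogeneity, reductivity or indecomposability.

### The classification

A *model* is one of the following manifolds $P$, with a symmetric tensor $g_0$ and a list of one-forms.

**I.** $(P,g_0)$ is Lorentzian of constant curvature, with $\dim P\ge2$. The list is empty.

**II.** $P=Q\times\mathbb R_t$, where $(Q,g_0)$ is a Lorentzian surface of constant curvature. The form is $\theta=dt+\alpha$, where $d\alpha$ is the area form of $Q$.

**III.** $P$ is a plane wave,
$$g_0=2\,du\,dv+\langle S(u)x,x\rangle du^2+|dx|^2,\qquad x\in\mathbb R^k,$$
with $S(u)$ symmetric. The forms are $du$ and
$$\theta_j=\langle\Phi_j,dx\rangle-\langle\Phi_j',x\rangle du,\qquad 1\le j\le r,$$
where $\Phi_j''=S\Phi_j$ and $0\le r<k$.

**IV.** $P=\{(u,v,x,z):x\in\mathbb R^k,\ z>0\}$ with $k\ge0$, and
$$g_0=z^{-2}(2\,du\,dv+|dx|^2+dz^2),\qquad \theta=z^{-2}du .$$

A Lorentzian metric on an open subset of $P\times\mathbb R^l_y$, $l\ge0$, is *standard* if
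$$g=w^2g_0+q .$$
Here $q$ is a quadratic form in the listed one-forms and the $dy^a$. The function $w>0$ and the coefficients of $q$ depend only on $y$, or on $(u,y)$ in type III.

**Theorem A.** *A standard metric has non-compact isotropy at every point. Conversely, if $\mathfrak h_p$ is non-compact for a dense set of points $p$, then $g$ is locally isometric to a standard metric near every point of a dense open set.*

**Corollary.**

1. *A locally homogeneous Lorentzian manifold with non-compact isotropy is standard near every point. The description can be chosen so that all Killing fields project to the space of the variables $y$ (or $(u,y)$ in type III), act transitively there, and preserve a Riemannian metric on it.*
2. *A compact Lorentzian manifold with non-compact isometry group is locally standard on a dense open set.*

We do not list the pairs $(w,q)$ that give homogeneous metrics. That problem contains the classification of homogeneous Riemannian manifolds.

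### Three conjectures

The *Schrödinger metrics* [So] are the metrics $c^2(g_0\pm\theta^2)$ of type IV, with $c$ constant.

**Theorem B.**

1. *A locally homogeneous Lorentzian manifold with indecomposable isotropy algebra has constant curvature, or is locally a plane wave, or is locally a Schrödinger space.*
2. *A reductive homogeneous Lorentzian space $G/H$ of dimension at least four with indecomposable, non-irreducible isotropy $H$ is locally a plane wave.*

Part 2 is Conjecture 1.2 of [GrL].

**Theorem C.** *Let $V$ be a parallel null vector field on a compact Lorentzian manifold. Then the flow of $V$ is equicontinuous, that is, it has compact closure in the isometry group.*

Mehidi and Zeghib [MZ] conjectured this; see also [Al, Conjecture 2.3]. They proved it when the foliation $V^\perp$ is not minimal, and reduced the general problem to the locally homogeneous case. Locally homogeneous plane waves were treated in [HKMZ].

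**Theorem D.** *A locally homogeneous pp-wave is a plane wave, or is locally the product of a three-dimensional pp-wave and a Euclidean space. In particular, an indecomposable one of dimension greater than three is a plane wave.*

Globke and Leistner [GlL] conjectured the last assertion and proved it when the curvature operator has rank greater than one. Our proof covers all ranks and is independent of Theorem A.

The main tool for Theorems A–C is Proposition 2. The null rotations at the points of one null leaf span an abelian algebra of Killing fields. Differentiating this algebra with respect to the leaf produces a null Killing field, and then either a Heisenberg-type algebra or a Schrödinger algebra.

## 2. Preliminaries

*Shrinking* means passing to a non-empty open subset. For the converse in Theorem A, it suffices to show that any non-empty open set can be shrunk so that $g$ is standard on it.

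**Cartan's theorem** ([Ol, Ch. 14]; see also [Fr, §3]). Let $F$ be the orthonormal frame bundle, or a reduction of it preserved by the Levi-Civita connection. The solder and connection forms give a coframe $\omega$ on $F$. Let $\kappa_r$ be the equivariant map on $F$ given by the components of $(R,\nabla R,\dots,\nabla^rR)$. Suppose that $\kappa_r$ and $\kappa_{r+1}$ have the same constant rank on an open set. There, the germs of Killing fields preserving $F$ form a locally constant sheaf, and evaluation of their lifts identifies each stalk with $\ker d\kappa_r$.

The ranks are bounded and lower semicontinuous, so the hypothesis holds for some $r$ after shrinking. Then all Killing germs come from one finite-dimensional algebra $\mathfrak g$. Moreover $\mathfrak h_p$ is the annihilator of a value of $\kappa_r$, so it is algebraic.

If $X(p)=0$, write $A_X=\nabla X|_p$. Then $[X,Y](p)=-A_XY(p)$.

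A *null rotation* about a null line $\Lambda=\mathbb R\ell$ is an endomorphism
$$A\xi=g(\ell,\xi)e-g(e,\xi)\ell,\qquad e\in\Lambda^\perp .$$
Equivalently, $A$ is skew, $A\Lambda=0$ and $A\Lambda^\perp\subset\Lambda$. Every nilpotent element of $\mathfrak{so}(1,n+1)$ is a null rotation. If $A\neq0$, then $\Lambda=\operatorname{im}A^2$ is its only invariant null line, and $\operatorname{im}A+\ker A=\Lambda^\perp$.

**Lemma 1.** *An algebraic subalgebra $\mathfrak h\subset\mathfrak{so}(1,n+1)$ satisfies one of the following.*

*(a) $\mathfrak h=\mathfrak{so}(D)\oplus\mathfrak k$, where the subspace $D$ contains a timelike vector and $\mathfrak k\subset\mathfrak{so}(D^\perp)$.*

*(b) $\mathfrak h$ preserves a unique null line and contains a non-zero null rotation about it.*

*If an algebraic subgroup of $O(1,n+1)$ preserves a null line and is indecomposable, then its Lie algebra contains all null rotations about that line.*

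*Proof.* Suppose the unipotent radical is non-zero. It preserves the null line of any non-zero element of its centre, so it consists of null rotations about that line. This gives (b).

Otherwise $\mathfrak h$ is stable under a Cartan involution [Mo]. Its $(-1)$-eigenspace is $e_0\wedge D'$, with $e_0$ timelike and $D'\subset e_0^\perp$. This space generates $\mathfrak{so}(D)$ for $D=\mathbb Re_0\oplus D'$, and the $(+1)$-eigenspace preserves $D'$. This gives (a).

For the last claim, the unipotent radical is generated by the null rotations $A$ in the Lie algebra. A reductive Levi factor preserves a line $\mathbb R\tau$ complementary to $\Lambda^\perp$. The subspace $\mathbb R\tau+\Lambda+\sum\operatorname{im}A$ is invariant and Lorentzian, so it is the whole space. ∎

The conditions (a) and (b) are semialgebraic in $\mathfrak h$, and so are the maps $\mathfrak h\mapsto D$ and $\mathfrak h\mapsto\Lambda$. After stratifying and shrinking, one case therefore holds for all $\mathfrak h_p$, with $D$ or $\Lambda$ a smooth $\mathfrak g$-invariant distribution.

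**Slices.** Let a Lie algebra $\mathfrak i$ act by vector fields. Write $\mathfrak i(p)$ for the space of values at $p$, and $\mathfrak i_p$ for the isotropy. A *slice* is a submanifold $\Sigma$ with $T_pM=T_p\Sigma\oplus\mathfrak i(p)$ for all $p\in\Sigma$. Near $\Sigma$, the action is the union of the local coset spaces of the pairs $(\mathfrak i,\mathfrak i_p)$, $p\in\Sigma$. Thus a diffeomorphism between slices of two actions that matches the isotropy algebras extends locally to an equivariant diffeomorphism.

## 3. The algebra generated by null rotations

Let $\mathfrak g$ be any finite-dimensional Lie algebra of Killing fields preserving a null line field $\Lambda$. Put
$$\mathfrak n_p=\{X\in\mathfrak g: X(p)=0,\ A_X\text{ is a null rotation about }\Lambda_p\}.$$

**Proposition 2.** *Suppose $\mathfrak n_p\ne0$ for all $p$. After shrinking, $m=\dim\mathfrak n_p$ is constant, and there are a function $u$ with $\ker du=\Lambda^\perp$, a smooth family of abelian subalgebras $\mathfrak a_s\subset\mathfrak g$, and a field $Z\in\mathfrak g$ with the following properties. A dot denotes the $s$-derivative of a section $X(s)\in\mathfrak a_s$.*

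1. *The form $g(Z,\cdot)$ is a positive multiple of $du$. Along $L_s=\{u=s\}$ the fields of $\mathfrak a_s$ lie in $\Lambda$, and $\mathfrak a_s=\mathfrak n_p\oplus\mathbb RZ$ for every $p\in L_s$.*
2. *For $Y\in\mathfrak g$, the function $\bar Y=Yu$ is a polynomial in $u$ of degree at most two. For $X\in\mathfrak a_s$ it has the form $\varepsilon(X)(u-s)^2$, and $\varepsilon(Z)=0$. The linear form $\varepsilon$ on $\mathfrak a_s$ is zero for every $s$ or for none.*
3. *The span $\mathfrak i=\sum_s\mathfrak a_s$ is an ideal of $\mathfrak g$. For a section $X$ and $Y\in\mathfrak g$,*
$$[X,Y]\equiv\bar Y(s)\dot X \pmod{\mathfrak a_s}.\tag{1}$$
4. *For sections $X,Y$,*
$$B(X,Y):=[X,\dot Y]=\varepsilon(X)Y+\varepsilon(Y)X-b(X,Y)Z.\tag{2}$$
*Here $b$ is a symmetric bilinear form on $\mathfrak a_s$. It is positive definite on each $\mathfrak n_p$, and $b(Z,\cdot)=\varepsilon$.*
5. *The span $\mathfrak j=\sum_s\ker(\varepsilon|_{\mathfrak a_s})$ is an ideal of $\mathfrak g$, and $[\mathfrak j,\mathfrak j]\subset\mathbb RZ$.*

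Note that $Z$ is central in $\mathfrak i$.

*Proof.* **Step 1: the foliation** (compare [Ze]). Shrink so that $m$ is constant. Let $\ell$ span $\Lambda$, and take $0\ne X\in\mathfrak n_p$. Consider the linear map
$$\sigma:T_pM\to\Lambda^\perp/\Lambda,\qquad \xi\mapsto\nabla_\xi\ell \bmod\Lambda .$$
It is invariant under the flow of $X$, which fixes $\ell(p)$ and acts trivially on the target. So $\sigma$ vanishes on $\operatorname{im}A_X$.

If $\xi\in\ker A_X$, then $X$ vanishes along the geodesic $\exp(t\xi)$. Hence $\nabla X$ is parallel along it, and so is its unique invariant null line, which is $\Lambda$. Thus $\sigma$ vanishes on $\ker A_X$, and therefore on $\Lambda^\perp$.

It follows that $\Lambda^\perp$ is integrable and that $\mathcal L_\ell g=0$ on $\Lambda^\perp$. Work in a coordinate box adapted to $\Lambda\subset\Lambda^\perp=\ker du$. Each $L_s/\Lambda$ is then a connected Riemannian manifold.

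The map $Y\mapsto\bar Y\partial_u$ is a homomorphism into the vector fields on an interval. We use Lie's classification of finite-dimensional algebras of such fields [Ol, Ch. 2]. After shrinking and changing $u$, the image lies in $\langle\partial_u,u\partial_u,u^2\partial_u\rangle$.

**Step 2: the algebras $\mathfrak a_s$.** Define
$$\mathfrak a_s=\{X\in\mathfrak g: X|_{L_s}\text{ lies in }\Lambda,\ \bar X'(s)=0\}.$$
Equivalently, $\bar X$ is a multiple $\varepsilon(X)$ of $(u-s)^2$, and $X$ induces the zero Killing field on $L_s/\Lambda$. These are linear conditions on the 1-jet of $X$ at any one point $p\in L_s$, and they depend smoothly on $p$. If $X(p)=0$, they say exactly that $X\in\mathfrak n_p$.

A non-zero Killing field cannot vanish on a hypersurface. Hence evaluation $\mathfrak a_s\to\Lambda_p$ is non-zero for some $p\in L_s$, and $\dim\mathfrak a_s=m+1$. So $\mathfrak a_s$ is smooth in $s$, and every $\mathfrak n_p$ with $p\in L_s$ is a hyperplane in it. Shrink so that $\varepsilon$ is zero for all $s$ or for none.

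For $X\in\mathfrak n_p$ and $Y\in\mathfrak a_s$ we have $[X,Y](p)=-A_XY(p)=0$. Since $\mathfrak n_p$ is a hyperplane, all brackets in $\mathfrak a_s$ vanish at $p$. They therefore vanish on $L_s$, and $\mathfrak a_s$ is abelian.

The flow of $Y\in\mathfrak g$ acts on $\mathfrak g$ by $e^{-t\operatorname{ad}Y}$, and it permutes the $\mathfrak a_s$ as it permutes the leaves. Differentiating gives (1). Since $\dot X\in\mathfrak i$, the span $\mathfrak i$ is an ideal.

**Step 3: a product on $\mathfrak a_s$.** Differentiating $\varepsilon(X(s))(u-s)^2$ in $s$ gives
$$\overline{\dot X}(s)=0,\qquad \overline{\ddot X}(s)=2\varepsilon(X).$$
By (1), $B(X,Y)=[X,\dot Y]$ lies in $\mathfrak a_s$. It depends only on the values $X(s),Y(s)$, since $\mathfrak a_s$ is abelian. Differentiating $[X,Y]=0$ shows that $B$ is symmetric.

Differentiating once more and using (1),
$$\tfrac{d}{ds}B(X,Y)\equiv[\dot X,\dot Y]+2\varepsilon(Y)\dot X\pmod{\mathfrak a_s}.$$
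Symmetrising in $X,Y$ replaces the right side by $\varepsilon(X)\dot Y+\varepsilon(Y)\dot X$. Thus
$$B(X,Y)-\varepsilon(X)Y-\varepsilon(Y)X\in\mathfrak z_s,\tag{3}$$
where $\mathfrak z_s$ is the kernel of the well-defined linear map $\mathfrak a_s\to\mathfrak g/\mathfrak a_s$, $X\mapsto\dot X$.

Let $p\in L_s$ and $X(s)\in\mathfrak n_p$, and choose $\tau\in T_pM$ with $du(\tau)=1$. The vector field $p'\mapsto X(u(p'))(p')$ lies in $\Lambda$ and vanishes at $p$. Differentiating it along $\tau$ gives
$$\dot X(p)\equiv-A_X\tau\pmod\Lambda,\qquad\text{hence}\qquad B(X,X)(p)=A_X^2\tau.\tag{4}$$
The first formula shows that $\mathfrak z_s\cap\mathfrak n_p=0$. The second, together with (3), shows that $\mathfrak z_s\ne0$.

So $\mathfrak z_s$ is a line, spanned by a smooth section $Z(s)$ which has no zero on $L_s$. Choose its sign so that $g(Z(s),\tau)>0$. Then (3) becomes (2). By (4),
$$b(X,X)\,g(Z,\tau)=g(A_X\tau,A_X\tau)\qquad(X\in\mathfrak n_p),$$
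so $b$ is positive definite on $\mathfrak n_p$. Since $\dot Z\in\mathfrak a_s$, we have $B(\cdot,Z)=0$. By (2), this gives $\varepsilon(Z)=0$ and $b(Z,\cdot)=\varepsilon$.

**Step 4: the line $\mathfrak z_s$ is constant.** The flows of $\mathfrak g$ also permute the lines $\mathfrak z_s$. Therefore
$$[Z,Y]\equiv\bar Y(s)\dot Z\pmod{\mathfrak z_s}\qquad(Y\in\mathfrak g).\tag{5}$$
For a section $Y$, differentiating $[Z,\dot Y]=0$ gives
$$B(\dot Z,Y)+[Z,\ddot Y]=0.\tag{6}$$

Suppose $\varepsilon\neq0$. Equations (2), (5) and (6) give
$$\varepsilon(\dot Z)Y+3\varepsilon(Y)\dot Z\in\mathfrak z_s .$$
Take $\varepsilon(Y)=1$. Applying $\varepsilon$ yields $\varepsilon(\dot Z)=0$, and then $\dot Z\in\mathfrak z_s$.

Suppose $\varepsilon=0$, and let $Y\in\mathfrak a_t$ for any $t$. By (5), $[Z(s),Y]=\mu Z(s)$ for some $\mu$. By (1) this bracket lies in $\mathfrak a_t$, so it commutes with $Y$, and $\mu^2=0$. Thus $Z(s)$ centralises $\mathfrak i$. Now (6) gives $B(\dot Z,\cdot)=0$, and definiteness of $b$ on $\mathfrak n_p$ gives $\dot Z\in\mathfrak z_s$.

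In both cases we may take $Z$ independent of $s$.

**Step 5: brackets between different leaves.** Let $Z,X_1(s),\dots,X_m(s)$ be a basis of $\mathfrak a_s$. The vectors $Z,X_a,\dot X_a$ are independent. On a small interval the same holds with difference quotients in place of the $\dot X_a$. Hence $\mathfrak a_s\cap\mathfrak a_t=\mathbb RZ$ for $s\ne t$.

If $X\in\mathfrak a_s$ and $Y\in\mathfrak a_t$ have $\bar X=\bar Y=0$, then (1) gives $[X,Y]\in\mathfrak a_s\cap\mathfrak a_t$. Thus $[\mathfrak j,\mathfrak j]\subset\mathbb RZ$. Finally, the flows of $\mathfrak g$ permute the spaces $\ker(\varepsilon|_{\mathfrak a_s})$, so $\mathfrak j$ is an ideal. ∎

Put $W_p=\sum_{X\in\mathfrak n_p}\operatorname{im}A_X$, which has dimension $m+1$.

**Lemma 3.** *Let $g_0$ be an $\mathfrak i$-invariant symmetric tensor with $g(Z,\cdot)=w^2g_0(Z,\cdot)$. Suppose we have $\dim M-m-1$ pointwise independent $\mathfrak i$-invariant one-forms. Then $w$ is $\mathfrak i$-invariant, and $q=g-w^2g_0$ is a quadratic form in these one-forms with $\mathfrak i$-invariant coefficients.*

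*Proof.* Since $Z$ is central in $\mathfrak i$, both $w$ and $q$ are invariant. Also $q(Z,\cdot)=0$. For $A=A_X$ with $X\in\mathfrak n_p$, invariance gives $q(A\xi,\eta)=-q(\xi,A\eta)$. This vanishes if $\xi$ or $\eta$ lies in $\Lambda^\perp$. By symmetry of $q$, it also vanishes for $\xi=\eta=\tau$. Thus $q(W,\cdot)=0$.

Invariant one-forms annihilate $W$, so the given forms are a basis of its annihilator. ∎

## 4. Proof of Theorem A

### 4.1 Standard metrics have non-compact isotropy

A vector field on $P$ that preserves $g_0$ and the listed forms, and also $u$ in type III, is Killing for $g$.

In type I, use the boosts of $P$. In type II, a boost of $Q$ lifts to a field preserving $\theta$. Adding a multiple of $\partial_t$ makes the lift vanish over the fixed point.

In type III, each solution of $\Psi''=S\Psi$ gives a Killing field of $g_0$,
$$X_\Psi=\Psi\cdot\partial_x-\langle\Psi',x\rangle\partial_v,\qquad\text{with}\qquad \mathcal L_{X_\Psi}\theta_j=\big(\langle\Phi_j,\Psi'\rangle-\langle\Phi_j',\Psi\rangle\big)du.\tag{7}$$
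The Wronskian in brackets is constant. Since $r<k$, we can take $\Psi(u_0)=0$ and $\Psi'(u_0)\ne0$ orthogonal to all $\Phi_j(u_0)$. Adding a multiple of $\partial_v$ gives a non-zero null rotation at any prescribed point of $\{u=u_0\}$.

In type IV, the following fields preserve $g_0$ and $\theta$:
$$T=\partial_u,\qquad J=2u\partial_u+x\cdot\partial_x+z\partial_z,\qquad Z=\partial_v,\qquad P_i=\partial_{x_i},$$
$$K_i=u\partial_{x_i}-x_i\partial_v,\qquad C=u^2\partial_u+u(x\cdot\partial_x+z\partial_z)-\tfrac12(|x|^2+z^2)\partial_v .$$
They span a transitive algebra $\mathfrak{sl}_2\ltimes\mathfrak{heis}_{2k+1}$. Its isotropy at $(0,v,x,z)$ is spanned by the null rotations
$$K_i+x_iZ,\qquad C+\tfrac12(|x|^2+z^2)Z.\tag{8}$$

For the converse, shrink as in Section 2. Either case (a) of Lemma 1 holds with $\dim D\ge2$, or case (b) holds and Proposition 2 applies.

### 4.2 Case (a) with $\dim D\ge3$

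Put $E=D^\perp$. The algebra $\mathfrak{so}(D)$ fixes no vector of $D$, and its invariant bilinear forms on $D$ are the multiples of $g$. Apply this to the second fundamental forms of the two distributions. We find that $E$ is autoparallel, and that $(\nabla_\xi\eta)^E=g(\xi,\eta)\nu$ for sections $\xi,\eta$ of $D$ and some field $\nu$ in $E$. Likewise $(\nabla_\xi\nu)^E=0$ for $\xi\in D$.

These conditions characterise local warped products with fibres tangent to $D$ [PR]. The fibres have full isotropy, so they have constant curvature by Schur's lemma. This is type I. The algebras $\mathfrak{so}(D_p)$ span the Killing algebra $\mathfrak i$ of the fibre, which is therefore an ideal of $\mathfrak g$.

### 4.3 Case (a) with $\dim D=2$

Let $\beta_p\in\mathfrak h_p$ be a generator of $\mathfrak{so}(D_p)$ with eigenvalues $\pm1$, smooth in $p$. Differentiating $\beta_p(p)=0$ shows that $D_p\subset\mathfrak g(p)$. Fix $p$ and put $\beta=\beta_p$.

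The 1-jet embedding of $\mathfrak g$ in $T_pM\oplus\mathfrak{so}(T_pM)$ shows that $\operatorname{ad}\beta$ is diagonalisable. Since it vanishes on $\mathfrak h_p$, its eigenspace decomposition is
$$\mathfrak g=\mathbb RE_-\oplus\mathfrak g_0\oplus\mathbb RE_+,$$
with eigenvalues $-1,0,1$.

Put $Y=[E_+,E_-]$ and write $[Y,E_\pm]=\lambda_\pm E_\pm$. The identity $0=[Y,Y]=(\lambda_++\lambda_-)Y$ gives $\lambda_-=-\lambda_+$. So $Z=Y-\lambda_+\beta$ is central in the ideal $\mathfrak i=\langle\beta,E_\pm,Z\rangle$. The quotient $\mathfrak i/\mathbb RZ$, with isotropy $\mathbb R\beta$, is the Killing algebra of a Lorentzian surface $Q$ of constant curvature.

The zero set of $\beta$ has codimension two and is transverse to $\langle E_+,E_-\rangle$. The field $Z$ is tangent to it. If $Z$ vanishes on it near $p$, then $Z=0$, because $Z$ commutes with $E_\pm$. Otherwise move $p$ along it so that $Z(p)\ne0$.

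In both cases the zero set contains a slice with constant isotropy $\mathbb R\beta$. Locally, then, $M=P\times\mathbb R^l$, where $P$ is the coset space of $(\mathfrak i,\mathbb R\beta)$.

If $Z=0$, then $P=Q$. Otherwise $P\to Q$ is a principal $\mathbb R$-bundle with an invariant connection form $\theta$, defined at the base point by $\theta(Z)=1$ and $\theta(E_\pm)=0$. Its curvature is a non-zero constant multiple of the area form, and we rescale $\theta$ accordingly.

Along the slice, $\beta$-invariance makes $E_\pm$ null and orthogonal to $Z$ and the $\partial_{y^a}$. Changing the sign of the metric of $Q$ if necessary, we obtain type I or II.

### 4.4 Case (b) with $\varepsilon=0$

Here $[\mathfrak i,\mathfrak i]=\mathbb RZ$, and $\mathfrak i$ is tangent to the leaves $L_s$. Keep $\mathfrak i$ fixed and shrink so that its orbits have constant dimension $k+1$.

For $X\in\mathfrak i_p$, the map $A_X$ is nilpotent on $\mathfrak i(p)$. It is zero on $T_pM/\mathfrak i(p)$, since $X$ annihilates the first integrals of the orbits. So it is a null rotation. Hence $\mathfrak i_p=\mathfrak n_p$ and $\dim\mathfrak i=k+m+1$.

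Choose a curve $p(s)\in L_s$ and a smooth basis $X_a(s)$ of $\mathfrak n_{p(s)}$. Define functions $f_a$ on $M$ by $X_a(s)=f_aZ$ along $L_s$. By (2),
$$\dot X_cf_a=b(X_a,X_c),$$
and this matrix is invertible. Thus $\{f_1=\dots=f_m=0\}$ is a submanifold transverse to the orbits. It contains a slice with coordinates $(u,y)$ in which the curve is $\{y=0\}$.

The isotropy along this slice depends only on $u$. Locally, therefore, $M=P\times\mathbb R^l$ with $\mathfrak i$ acting on the first factor, where $P$ is the union of the orbits through the curve.

Let $g_0$ be the induced Lorentzian metric on $P$. Reparametrise $u$ so that $g_0(Z,\cdot)=du$. Choose $Y_1,\dots,Y_k\in\mathfrak i$ which, with $Z$, give a basis of the tangent spaces of the orbits. Use the coordinates
$$(u,v,x)\mapsto\exp\Big(vZ+\sum x_iY_i\Big)\,p(u).$$
There is an invariant coframe $du$, $dx_i$, $dv+\langle Fx,dx\rangle$ for the subalgebra $\langle Z,Y_i\rangle$, with $F$ constant and skew. Hence
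$$g_0=2\,du\,(dv+\langle Fx,dx\rangle)+h,$$
where $h$ is quadratic in $du,dx$ with coefficients depending only on $u$. Every field of $\mathfrak i$ commutes with $Z$, and with the $Y_i$ modulo $Z$. So it acts on $x$ by a $u$-dependent translation.

We now make the usual change to Brinkmann coordinates (compare [GlL, Appendix]).

* A $u$-dependent linear change of $x$ makes the $dx\,dx$ part Euclidean.
* A $u$-dependent rotation, found by solving a linear ODE, removes the skew part of the terms $x_i\,dx_j\,du$.
* Adding to $v$ a quadratic polynomial in $x$ removes the remaining $dx\,du$ terms.
* A $u$-dependent translation of $x$, with a further change of $v$, removes the affine part of the coefficient of $du^2$.

Then $g_0$ is as in model III, and $\mathfrak i$ still acts on $x$ by $u$-dependent translations. The Killing equation gives
$$\mathfrak i=\mathbb R\partial_v\oplus\{X_\Psi:\Psi\in\mathcal U\}.$$
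Here $\mathcal U$ is a $(k+m)$-dimensional space of solutions of $\Psi''=S\Psi$, whose values span $\mathbb R^k$ at every $u$.

Let $\Phi_1,\dots,\Phi_r$, with $r=k-m<k$, be a basis of the orthogonal space of $\mathcal U$ for the Wronskian. If a combination $\Phi$ vanishes at some $u$, then $\Phi'(u)$ is orthogonal to $\mathbb R^k$, so $\Phi=0$. Thus the forms $du,\theta_j,dy^a$ are pointwise independent. They are invariant by (7), and there are $\dim M-m-1$ of them. Lemma 3 gives type III.

### 4.5 Case (b) with $\varepsilon\ne0$

Assume that $0$ is in the range of $u$. The algebra $\mathfrak i$ maps onto $\langle\partial_u,u\partial_u,u^2\partial_u\rangle$. By (1), the kernel $\mathfrak r$ satisfies $[\mathfrak r,\mathfrak i]\subset\mathfrak j$, so it is solvable. Levi's theorem gives lifts $T,J,C\in\mathfrak i$ of $\partial_u,2u\partial_u,u^2\partial_u$ with
$$[J,T]=-2T,\qquad [J,C]=2C,\qquad [T,C]=J .$$
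We have $\mathfrak a_s=e^{-s\operatorname{ad}T}\mathfrak a_0$, and $B(X,Y)=[X,[Y,T]]$ on $\mathfrak a_0$.

The operator $\operatorname{ad}J$ is diagonalisable and preserves $\mathfrak a_0$. So $\mathfrak a_0$ contains a vector $C+R$ of weight $2$, with $R\in\mathfrak r$. Then $2R=[J,R]\in\mathfrak j$.

Let $Y\in\mathfrak a_0$ with $\varepsilon(Y)=0$. Then $[C,Y]=-[R,Y]\in\mathbb RZ$. Modulo $\mathbb RZ$, formula (2) gives
$$Y\equiv B(C+R,Y)\equiv[C,[Y,T]]=[J,Y].$$
Hence $\ker(\varepsilon|_{\mathfrak a_0})=\mathbb RZ\oplus\mathfrak k$, where $\mathfrak k$ has weight $1$ and dimension $k=m-1$. The space $[C,\mathfrak k]$ has weight $3$ and lies in $\mathbb RZ$, so it is zero.

Thus $\mathfrak k$ generates $k$ copies of the standard $\mathfrak{sl}_2$-module, and
$$\mathfrak j=\mathbb RZ\oplus\mathfrak k\oplus[T,\mathfrak k].$$
Weight $2$ does not occur here. Therefore $R=0$, $C\in\mathfrak a_0$ and $\mathfrak i=\mathfrak{sl}_2\ltimes\mathfrak j$.

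The form $b$ is positive definite on $\mathfrak k$, because $\mathfrak a_0=\mathfrak n_p\oplus\mathbb RZ$ and $b(Z,\cdot)=\varepsilon$. Choose an orthonormal basis $K_i$ and put $P_i=[T,K_i]$. Then $[P_i,K_j]=-\delta_{ij}Z$ by (2), and $[P_i,P_j]=0$ by weights. So $\mathfrak i$ is the algebra of model IV in §4.1.

For $p\in L_0$, the hyperplane $\mathfrak n_p\subset\mathfrak a_0$ has a basis $K_i+x_iZ$, $C+\rho Z$. The brackets give $B(C,C)=2C$ and $B(C,K_i)=K_i$. Hence $b(C,C)=b(C,K_i)=0$, while $b(C,Z)=1$. In this basis,
$$b|_{\mathfrak n_p}=\begin{pmatrix}I&x\\x^{\top}&2\rho\end{pmatrix}.$$
Positivity gives $2\rho=|x|^2+z^2$ for some $z>0$. So $\mathfrak n_p$ is the model isotropy (8).

By (4), the values of $J,P_i,Z$ at $p$ form a basis of $W_p$. Hence $\mathfrak i(p)=W_p\oplus\mathbb RT(p)$ and $\mathfrak i_p=\mathfrak n_p$.

The common zero set of $\mathfrak n_p$ is a submanifold with tangent space $W_p^\perp$ at $p$. It is transverse to the orbit, so it contains a slice with constant isotropy $\mathfrak n_p$. Locally $M=P\times\mathbb R^l$ with $P$ the model IV. Lemma 3, applied to $\theta$ and the $dy^a$, gives type IV. This proves Theorem A. ∎

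### 4.6 Proof of the Corollary

(1) The normal form holds near one point, hence near all points. In each case $\mathfrak i$ is an ideal, so $\mathfrak g$ acts transitively on the local space of $\mathfrak i$-orbits. The linear isotropy of this action factors through $\mathfrak h_p/\mathfrak i_p$. It suffices to show that it preserves an inner product.

This is clear in case (a). In case (b), a Levi factor of $\mathfrak h_p$ is an algebraic subalgebra of $\mathfrak{so}(1,1)\oplus\mathfrak{so}(n)$. If it were not contained in $\mathfrak{so}(n)$, it would contain the boost. The boost and a null rotation span a Borel subalgebra of some $\mathfrak{so}(1,2)$. A tensor annihilated by this Borel subalgebra is annihilated by $\mathfrak{so}(1,2)$. Then $\mathfrak{so}(1,2)\subset\mathfrak h_p$, contradicting the invariance of $\Lambda$.

(2) We use the standard recurrence argument [Fr, §3]. For almost every $p$, Poincaré recurrence gives isometries $f_j\to\infty$ with $f_jp\to p$. The isometry group acts properly on frames. So for a frame $z$ at $p$ we have $f_jz=z_jh_j$, with $z_j\to z$ and $h_j\to\infty$ in $O(1,n+1)$.

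Then $h_j\kappa_r(z)\to\kappa_r(z)$. Orbits of algebraic groups are locally closed, so the stabiliser of $\kappa_r(z)$ is a non-compact algebraic group. By Cartan's theorem, $\mathfrak h_p$ is non-compact on a dense set, and Theorem A applies. ∎

## 5. Proof of Theorem B

(1) In case (a) of Lemma 1, indecomposability gives $D=TM$, and the curvature is constant. In case (b) it gives $m=n$.

If $\varepsilon=0$, then §4.4 gives $k=n$ and $M=P$, which is a plane wave. If $\varepsilon\neq0$, then §4.5 gives $l=0$ and $g=c^2(g_0+\lambda\theta^2)$ with $c,\lambda$ constant. For $\lambda=0$ this is anti-de Sitter space. Otherwise a rescaling $(u,v)\mapsto(tu,v/t)$ makes $\lambda=\pm1$.

(2) Let $\mathfrak g'=\mathfrak h'\oplus\mathfrak m$ be the reductive decomposition, viewed in the Killing fields near the base point $p$. The group $H$ preserves a degenerate subspace, hence a null line.

Identify Killing germs with their 1-jets in $T_pM\oplus\mathfrak{so}(T_pM)$. The Zariski closure of $H$ in $O(T_pM)$ preserves $\mathfrak g'$, $\mathfrak m$, the null line and all $\nabla^jR|_p$. By Lemma 1 and Cartan's theorem, the algebra $\mathfrak n$ of all null rotations about that line consists of Killing germs. They normalise both $\mathfrak g'$ and $\mathfrak m$.

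The transitive algebra $\mathfrak g=\mathfrak g'+\mathfrak n$ has isotropy $\mathfrak h'+\mathfrak n$, so it preserves a null line field. Proposition 2 applies with $m=n\ge2$. By homogeneity, its conclusions hold near $p$.

Suppose $\varepsilon\neq0$. Choose $T\in\mathfrak m$ with $du(T(p))=1$. For $X\in\mathfrak n$, equations (1) and (2) give
$$2\varepsilon(X)X-b(X,X)Z=[X,[X,T]]\in\mathfrak m .$$
Since $n\ge2$, we can choose $X\ne0$ with $\varepsilon(X)=0$. This gives $Z\in\mathfrak m$. Choosing next $X$ with $\varepsilon(X)\ne0$ gives $X\in\mathfrak m$. This is impossible, because $X(p)=0$.

Hence $\varepsilon=0$, and §4.4 with $m=n$ shows that $M$ is locally a plane wave. ∎

## 6. Proof of Theorem C

The passage to a compact locally homogeneous piece follows an idea of [MZ], and syndetic hulls [FG] were used for this problem in [MZ, HKMZ]. The new ingredients are the ideal of Proposition 2 and a dimension count, which rests on the next lemma.

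**Lemma 4.** *Let $S$ be a simply connected solvable Lie group, $N$ a connected nilpotent normal subgroup, and $A$ a closed connected subgroup of dimension $m$. Suppose a discrete subgroup $\Delta\subset S$ acts properly and cocompactly on $S/A$. Then $\operatorname{Lie}N$ has a subalgebra $\mathfrak l$ of codimension at most $m$ such that $\exp\mathfrak l$ has relatively compact image in $\Delta\backslash S$.*

*Proof.* Take an Ado representation that is unipotent on the nilradical, and add a faithful unipotent representation of $S/[S,S]$. This embeds $S$ as a closed subgroup of $GL_d(\mathbb R)$, with $N$ unipotent.

Let $G_1$ and $G_2\subset G_1$ be the identity components of the real Zariski closures of $S$ and $\Delta$. Passing to a subgroup of finite index, assume $\Delta\subset G_2$. The structure theory of solvable algebraic groups gives $G_i=T_i\ltimes G_i^+$. Here $T_i$ is a compact torus, and $G_i^+$ is the contractible normal subgroup of elements with positive eigenvalues. The commutator groups are unipotent, and $[G_1,G_1]=[S,S]$.

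The discrete group $[\Delta,\Delta]$ is Zariski dense in $U=[G_2,G_2]$, hence cocompact in it [Ra, Ch. II]. So $\Delta$ has discrete image in the vector group $G_2/T_2U\cong G_2^+/U$. Let $L\subset G_2^+$ be the preimage of the linear span of this image. Then $L$ is contractible, and $\Delta$ is cocompact in $T_2L$.

The torsion-free group $\Delta$ acts properly and cocompactly on both contractible manifolds $T_2L/T_2$ and $S/A$. Comparing cohomological dimensions gives
$$\dim L=\dim S-m .$$

Let $\pi$ be the projection of $G_1$ onto the vector group $G_1/T_1[S,S]$. Then $\pi(S)$ is a linear subspace, and $S^+=G_1^+\cap\pi^{-1}(\pi(S))$ is a Lie group of dimension at most $\dim S$. It contains $N$. It also contains $L$, because $\pi(L)$ is the span of $\pi(\Delta)$.

Hence $\mathfrak l=\operatorname{Lie}L\cap\operatorname{Lie}N$ has codimension at most $m$ in $\operatorname{Lie}N$. Finally, write $T_2L=\Delta K$ with $K$ compact. Then $\exp\mathfrak l\subset\Delta(K\cap S)$. ∎

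Now let $M$ be compact and $V$ parallel and null. Let $F$ be the bundle of null frames $(V,e_1,\dots,e_n,e_+)$, with structure group $H_0=O(n)\ltimes\mathbb R^n$. The orbit of a frame under the isometry group is a closed embedded copy of that group [Ko, Ch. I]. So it suffices to find one frame whose orbit under the lifted flow of $V$ is relatively compact.

**Step 1: a closed level set.** Choose $r$ so that $\kappa_r$ attains the largest rank attained by any $\kappa_j$. Let $F^*$ be the open set where it does so. Cartan's theorem applies on $F^*$.

In the coframe $\omega$, the differential $d\kappa_r$ is a function of $\kappa_{r+1}$. So for $z\in F^*$, the whole level set $F_z$ of $\kappa_{r+1}$ through $z$ lies in $F^*$. It is a closed submanifold of $F$, invariant under the flow of $V$, and $\omega(TF_z)$ is a fixed subspace.

Orbits of unipotent linear groups are closed, by the Kostant–Rosenlicht theorem. Hence the $H_0$-orbit of $\kappa_{r+1}(z)$ is closed. Since $M$ is compact, the stabiliser $H$ of $\kappa_{r+1}(z)$ acts cocompactly on $F_z$.

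As $H$ is algebraic, $A=H\cap\mathbb R^n$ is a vector group and $H/A$ is compact. So $A$ acts freely, properly and cocompactly on the component $Y$ of $F_z$ through $z$. If $A$ is trivial for some $z\in F^*$, then $Y$ is compact and we are done.

Otherwise Proposition 2 applies to the algebra $\mathfrak g$ of local Killing fields commuting with $V$. Choose $z\in F^*$ over a point $p$ where its conclusions hold. The fields of $\mathfrak g$ preserve the closed form $g(V,\cdot)$, so their image on the local leaf space has dimension at most one. Hence $\varepsilon=0$. Since $V$ lies in every $\mathfrak a_s$, we have $\mathbb RZ=\mathbb RV$.

We thus have an ideal $\mathfrak i\supset\mathfrak n_p$ with $[X,X']=\Omega(X,X')V$ for a skew form $\Omega$. Let $X_a$ be a basis of $\mathfrak n_p$. By (2), $\Omega$ is non-degenerate on the span of the $X_a$ and $\dot X_a$. Therefore
$$\operatorname{rank}\Omega\ge2m,\qquad m=\dim\mathfrak n_p=\dim A.\tag{9}$$

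**Step 2: $Y$ is a quotient $\Gamma\backslash G$.** The structure functions of $\omega$ are constant on $Y$. So the $\omega$-constant fields tangent to $Y$ form a Lie algebra. It commutes with the lifts of $\mathfrak g$, and evaluation at $z$, with a change of sign, identifies it with $\mathfrak g$. Under this identification $\mathfrak n_p$ corresponds to $\operatorname{Lie}A$. The lift of $V$ is itself $\omega$-constant, because $\nabla V=0$.

We claim that an $\omega$-constant field with solder component in $V^\perp$ is complete. Fix a null field $V_+$ on $M$ with $g(V,V_+)=1$. The frames ending in $V_+$ form a compact set $F_0$, and $F=F_0\times\mathbb R^n$. Write an integral curve as $(z_0(t),c(t))$.

The element $c\in\mathbb R^n$ changes a vector of $V^\perp$ by a multiple of $V$ that is linear in $c$. So the velocity of the curve in $M$ is $O(1+|c|)$. The $\mathbb R^n$-component of the connection form along the curve is constant. It is also the sum of $\dot c$, a constant linear map applied to $c$, and the bounded tensor $\nabla V_+$ applied to that velocity. Hence $|\dot c|\le\mathrm{const}\cdot(1+|c|)$, which proves the claim.

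Let $G$ be the simply connected group of $\mathfrak g$. Let $\delta:\tilde Y\to G$ be the developing map, which takes $\omega$-constant fields to left-invariant ones. Let $\eta$ be the pull-back of $g(V,\cdot)$ to $Y$; it is closed and $\omega$-constant. If $\eta=0$, all our fields are complete, and $\delta$ is a diffeomorphism.

Otherwise $\eta$ descends to a nowhere-zero form on the compact manifold $Y/A$. So $Y$ carries a complete $A$-invariant vector field on which $\eta=1$. A primitive $\tilde Y\to\mathbb R$ of $\eta$ is therefore a trivial fibration with connected fibres.

This primitive is the composite of $\delta$ with a homomorphism $G\to\mathbb R$, whose fibres are connected and simply connected. By the claim, $\delta$ maps each fibre to the corresponding fibre by a covering, hence bijectively. Again $\delta$ is a diffeomorphism.

Thus $Y=\Gamma\backslash G$ with $\Gamma$ discrete. Both $A$ and the flow of $V$ act by right translations.

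**Step 3: the dimension count.** Let $N\supset A$ be the closed connected normal subgroup with Lie algebra $\mathfrak i$. Auslander's theorem [Ra, Theorem 8.24] says that, for $\Gamma$ discrete and $N$ closed, connected, solvable and normal, the identity component $S$ of $\overline{\Gamma N}$ is solvable.

Since $\Gamma S=\overline{\Gamma N}$, the orbit $(\Gamma\cap S)\backslash S$ is closed in $Y$. So $A$ acts properly and cocompactly on it. Replace $S$ by its universal cover, and let $\Delta$ be the preimage of $\Gamma\cap S$. Then $\Delta$ acts properly and cocompactly on $S/A$. Lemma 4 gives a subalgebra $\mathfrak l\subset\mathfrak i$ of codimension at most $m$.

Suppose $V\notin\mathfrak l$. Then $[\mathfrak l,\mathfrak l]\subset\mathfrak l\cap\mathbb RV=0$. So $\mathfrak l+\mathbb RV$ is an $\Omega$-isotropic subspace of codimension at most $m-1$. But (9) forces every isotropic subspace to have codimension at least $m$.

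Hence $V\in\mathfrak l$, and the $V$-orbit of the identity coset is relatively compact. ∎

## 7. Proof of Theorem D

Locally,
$$g=2\,du\,dv+2H(u,x)\,du^2+|dx|^2,\qquad x\in\mathbb R^n .$$
The curvature is given by $Q=\operatorname{Hess}H$. In this section gradients, Hessians and Laplacians are taken in $x$. By homogeneity we may assume that $Q$ is nowhere zero.

The curvature then determines the line $\mathbb R\partial_v$. A local isometry therefore multiplies $\partial_v$ and $du$ by constants, acts on $x$ by $u$-dependent Euclidean motions, and preserves $Q\otimes du^2$. It changes $\varphi=\log|Q|$ by a constant.

Put $a=\nabla\varphi$. By homogeneity, $|a|$, $\Delta\varphi$ and $e^{-\varphi}\operatorname{tr}Q$ are constant. Hence
$$0=\tfrac12\Delta|a|^2=|\operatorname{Hess}\varphi|^2,$$
and $a$ depends only on $u$.

If $a=0$, then $|Q|$ and $\operatorname{tr}Q$ are independent of $x$. Since $\Delta Q=\operatorname{Hess}(\operatorname{tr}Q)=0$, we get
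$$0=\tfrac12\Delta|Q|^2=|\nabla Q|^2 .$$
So $g$ is a plane wave.

If $a\ne0$, put $\nu=a/|a|$ and $Q^\circ=Q-Q(\nu,\nu)\,\nu\otimes\nu$. By homogeneity, $Q(\nu,\nu)=c_1e^\varphi$ and $|Q^\circ|=c_2e^\varphi$ with constants $c_1,c_2$. Since partial derivatives commute,
$$\partial_\nu^2Q=\operatorname{Hess}\big(Q(\nu,\nu)\big)=c_1e^\varphi\,a\otimes a .$$
Therefore $\partial_\nu^2Q^\circ=0$. Along a line in direction $\nu$, the function $|Q^\circ|^2=c_2^2e^{2\varphi}$ is then a polynomial. This forces $c_2=0$.

The section $\nu$ of $\partial_v^\perp/\mathbb R\partial_v$ is invariant under local isometries, and its covariant derivative is $du\otimes\nu'(u)$. So $|\nu'|^2du^2$ and $e^\varphi du^2$ are both invariant, and their ratio is constant. The first is independent of $x$ and the second is not. Hence $\nu'=0$.

After a constant rotation, $H=f(u)e^{|a|x_1}$ plus a function affine in $x$. A change of coordinates
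$$x\mapsto x+\gamma(u),\qquad v\mapsto v-\langle\gamma',x\rangle+\chi(u)$$
removes the affine part and changes only $f$. The metric is then the product of a three-dimensional pp-wave and $\mathbb R^{n-1}$.

A locally homogeneous manifold that is locally a product is decomposable [GlL, §2]. This gives the last assertion. ∎

## References

[ACG] D. Alekseevsky, I. Chrysikos, A. Galaev, *Reductive homogeneous Lorentzian manifolds*, Differential Geom. Appl. 84 (2022).

[Al] S. Allout, *Closed locally symmetric spacetimes*, arXiv:2610.25542.

[CD] M. Cahen, L. Defrise, *Lorentzian 4 dimensional manifolds with "local isotropy"*, Comm. Math. Phys. 11 (1968).

[DZ] S. Dumitrescu, A. Zeghib, *Géométries lorentziennes de dimension 3 : classification et complétude*, arXiv:math/0703846.

[FG] D. Fried, W. Goldman, *Three-dimensional affine crystallographic groups*, Adv. Math. 47 (1983).

[Fr] C. Frances, *Lorentz dynamics on closed 3-manifolds*, arXiv:1804.08695.

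[GlL] W. Globke, T. Leistner, *Locally homogeneous pp-waves*, J. Geom. Phys. 108 (2016); arXiv:1410.3572.

[GrL] S. Greenwood, T. Leistner, *Lorentzian homogeneous structures with indecomposable holonomy*, arXiv:2404.17470.

[HKMZ] M. Hanounah, I. Kath, L. Mehidi, A. Zeghib, *Topology and dynamics of compact plane waves*, arXiv:2309.14955.

[Ko] S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.

[Ma] M. A. H. MacCallum, *Spacetimes with continuous linear isotropies III: null rotations*, arXiv:2106.01213.

[MCWH] D. McNutt, A. Coley, L. Wylleman, S. Hervik, *Locally boost isotropic spacetimes and the type $D^k$ condition*, preprint, 2019.

[Mo] G. D. Mostow, *Self-adjoint groups*, Ann. of Math. 62 (1955).

[MZ] L. Mehidi, A. Zeghib, *On completeness and dynamics of compact Brinkmann spacetimes*, arXiv:2205.07243.

[Ol] P. Olver, *Equivalence, Invariants, and Symmetry*, Cambridge University Press, 1995.

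[PR] R. Ponge, H. Reckziegel, *Twisted products in pseudo-Riemannian geometry*, Geom. Dedicata 48 (1993).

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[So] D. T. Son, *Toward an AdS/cold atoms correspondence: a geometric realization of the Schrödinger symmetry*, Phys. Rev. D 78 (2008).

[Ze] A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds I, II*, Geom. Funct. Anal. 9 (1999); *Remarks on Lorentz symmetric spaces*, Compos. Math. 140 (2004).
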